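\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,cite}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\spark}{spark}
\DeclareMathOperator{\Enc}{Enc}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Near-linear inapproximability of the sparsest vector in a real subspace via hashed marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of finding the sparsest nonzero vector in a subspace of $\mathbb{R}^N$, or equivalently, of computing the spark of a matrix. We show that approximating it within a factor $N^{1-\varepsilon}$ is NP-hard under randomized polynomial-time reductions, for every fixed $\varepsilon>0$. The exponent is optimal. To our knowledge, such reductions were previously available only for constant factors. We encode a Boolean formula as a consensus problem among agents that hold signed tables, and halve the number of variables per agent repeatedly without creating sparse solutions. A hashed tensor power then raises the resulting gap almost to the dimension. The construction outputs a matrix with entries in $\{-1,0,1\}$, is valid over all fields at once, and does not use the PCP theorem.
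\end{abstract}

\section{Introduction}
\IEEEPARstart{S}{parse} vectors in linear subspaces arise in several areas of signal processing, optimization and control, such as sparse representation \cite{DE}, null space methods \cite{CP}, robust subspace recovery \cite{HM} and estimation under sensor attacks \cite{FTD}. The basic quantity is the spark of a matrix, i.e., the smallest number of linearly dependent columns. It determines how sparse a solution of a linear system must be for uniqueness to be guaranteed, and how many corrupted measurements an estimator can tolerate. Computing it has been known to be NP-hard since the 1980s. Over the real numbers, however, the published lower bounds leave open whether it can be efficiently approximated within a factor such as $\sqrt N$, or even $N^{0.01}$, where $N$ is the number of columns.

\subsection{Contributions of this work}
We show that, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time algorithm achieves a factor $N^{1-\varepsilon}$. Since a factor $N$ is trivial, this determines the approximation exponent of the problem.

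The main obstacle is cancellation. The equations are homogeneous and the unknowns may have either sign, so a small part of a construction tends to carry a sparse solution of its own, unrelated to the encoded formula. We first develop a splitting operation that creates no such solutions. It halves the size of each local problem and multiplies the number of local problems by an absolute constant. Logarithmically many applications give a polynomial gap with a small exponent.

We then turn to the exponent, which ordinary tensor powers leave unchanged. We introduce a hashed tensor power, in which all but two of the tensor indices are compressed into a single group element. It preserves the lower bound on the spark up to a constant factor, while its length is only slightly larger than that bound.

The reduction is randomized, with one-sided error. We do not obtain the same conclusion from $\mathrm{P}\neq\mathrm{NP}$ alone.

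\subsection{Related work}
Exact NP-hardness goes back to \cite{McC,CP}; see also \cite{TP}. The best known approximation factor is $O(N/\log N)$ \cite{BK}. The work closest to ours is that of Bhattiprolu, Guruswami, Lee and Ren \cite{BGLR}. They create a constant gap by means of the kernel of a random sign matrix and amplify it by tensoring. This rules out every constant factor if $\mathrm{NP}\not\subseteq\mathrm{BPP}$, and certain factors of the form $N^{o(1)}$ under stronger assumptions. Table~\ref{tab} summarizes the comparison.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|c|}
\hline
Factor & Reduction from NP & Reference\\ \hline\hline
exact & polynomial & \cite{McC,CP}\\ \hline
any constant & randomized polynomial & \cite{BGLR}\\ \hline
$2^{(\log N)^{1-\varepsilon}}$ & randomized quasi-polynomial & \cite{BGLR}\\ \hline
$N^{\Omega(1/\log\log N)}$ & randomized subexponential & \cite{BGLR}\\ \hline
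$N^{1-\varepsilon}$ & randomized polynomial & this paper\\ \hline
\end{tabular}
\caption{Hardness of the sparsest vector problem over $\mathbb{R}$.}
\label{tab}
\end{table}

Over a finite field the spark is the minimum distance of a code \cite{Vardy,DMS}, and its lattice counterpart is the shortest vector problem. These areas have advanced rapidly. We refer to \cite{Gao} for an account of Song's polynomial-factor hardness result for the closest vector problem, and to \cite{SVP} for the recent results on shortest vectors and minimum distance. Statements of this kind do not imply the real case. A dependency modulo a prime need not lift to a real one, and a long integer vector may well be sparse.

Several ingredients of our proof have precedents. Signed combinations of local assignments with matching marginals appear in \cite{ABSS} and, together with a recursive reduction of their size, in \cite{DKRS}. Iterating a transformation with constant overhead logarithmically many times is the scheme of \cite{Dinur}. The use of expansion to prevent cancellation comes from \cite{SS}, and its weighted form from \cite{BGIKS}. Improving an exponent by compressing a product construction is familiar from the clique problem \cite{Zuck}. The only external constructions we rely on are the codes of \cite{Spielman} and the expanders of \cite{KT}, stated below as Lemmas~\ref{lem:code} and~\ref{lem:KT}.

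\subsection{Structure of the paper}
Section~\ref{sec:basic} introduces the problem and the basic reduction, and states the main result. Section~\ref{sec:amp} describes the amplification step. The analysis of both constructions is postponed to Section~\ref{sec:analysis}, and Section~\ref{sec:concl} lists some remaining questions. The preparatory lemmas are proved in the Appendix.

\subsection*{Notation}
$\N$ denotes the non-negative integers, $[m]=\{1,\ldots,m\}$, and $\F$ is an arbitrary field. An integer matrix is viewed over $\F$ in the natural way. For a finite set $X$ and $v\in\F^X$, the weight $\|v\|_0$ is the cardinality of the support of $v$. The image of $v$ under a map $\pi:X\to X'$ is the vector $\pi_\#v\in\F^{X'}$ given by
\[
(\pi_\#v)(x')=\sum_{x:\,\pi(x)=x'}v(x).
\]
If $\pi$ restricts assignments to a subset $J$ of their variables, we call $\pi_\#v$ the marginal of $v$ on $J$.

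\section{Sparsest vectors and consensus systems}\label{sec:basic}
\subsection{Problem set-up}
For an integer matrix $H$ with $N$ columns, let
\[
\spark_\F(H)=\min\{\|z\|_0:\ z\in\F^N\setminus\{0\},\ Hz=0\},
\]
with $\min\emptyset=\infty$. We reduce from satisfiability of a 3-CNF formula $\varphi$ with at most $n$ variables and at most $n$ clauses, where $n\geq2$.

The reduction passes through the following objects. A \emph{consensus system} consists of finitely many variables with values in an alphabet $\Sigma$, and finitely many agents. Each agent $i$ has
\begin{enumerate}
\item a set $V_i$ of variables;
\item a list of constraints, each involving at most $r$ variables of $V_i$, where $r$ is a constant fixed in \eqref{eq:const};
\item three subsets $J_i^1,J_i^2,J_i^3\subseteq V_i$, not necessarily distinct, called its \emph{interfaces}.
\end{enumerate}
The \emph{width} of the system is $\max_i|V_i|$. Let $X_i\subseteq\Sigma^{V_i}$ be the set of assignments that meet the constraints of agent $i$. The system is \emph{satisfiable} if some assignment of all variables restricts to an element of $X_i$ for every $i$.

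A \emph{solution} over $\F$ is a family of tables $z_i\in\F^{\Sigma^{V_i}}$, with $z_i$ supported on $X_i$, such that $z_i$ and $z_{i'}$ have the same marginal on $J$ whenever $J$ is an interface of both $i$ and $i'$. Its weight is $\sum_i\|z_i\|_0$. The solutions form the kernel of a matrix with entries in $\{-1,0,1\}$, which we call the matrix of the system.

A satisfiable system with $m$ agents has a $0/1$ solution of weight $m$, in which each table indicates the restriction of one satisfying assignment. We call a system \emph{$g$-sound} if, over every field, its only solution of weight at most $g$ is zero.

\subsection{Hash functions and structural requirements}
A family of maps $\pi_1,\ldots,\pi_k$ on a finite set $X$ is \emph{$(L,\eta)$-lossless} if
\begin{equation}\label{eq:lossless}
\frac1k\sum_{\tau=1}^k|\pi_\tau(U)|\geq(1-\eta)|U|
\end{equation}
for every $U\subseteq X$ with $|U|\leq L$. We hash long strings by combining such a family with the following codes.

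\begin{lemma}[Spielman \cite{Spielman}]\label{lem:code}
There are an integer $c\geq1$ and $\gamma\in(0,1]$ such that, for every $p\geq1$, one can construct in time polynomial in $p$ a linear map $\Enc:\F_2^p\to\F_2^{cp}$ with $\|\Enc(u)\|_0\geq\gamma cp$ for all $u\neq0$, together with a circuit of binary XOR gates that computes it and has at most $cp$ inputs and gates in total.
\end{lemma}

Here padding with constant zeros is allowed, so that all lengths $p$ are covered. Fix the absolute constants
\begin{equation}\label{eq:const}
\begin{gathered}
\rho=64c,\quad r=\rho+1,\quad b=8rc,\quad B=4b,\\
w_0=64b,\quad \eta_0=\gamma/12,\quad k=\lceil2(\rho+1)/\eta_0\rceil.
\end{gathered}
\end{equation}
Given an integer $g\geq2^k$, let $\Sigma$ be a vector space over $\F_2$ with $g^2\leq|\Sigma|<2g^2$, and let $G_1,\ldots,G_k:\Sigma^\rho\to\Sigma$ be maps stored as look-up tables. Soundness will depend on the following property, which random maps have with probability at least $2/3$ (Lemma~\ref{lem:random}).

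\begin{assumption}[Lossless hashing]\label{ass}
The family $G_1,\ldots,G_k$ is $(g,\eta_0)$-lossless.
\end{assumption}

For $p\geq64$, apply $\Enc$ to each bit position separately to obtain a map $\Sigma^p\to\Sigma^{cp}$. Pad its output with zeros and cut it into $T=\lceil cp/\rho\rceil\leq2cp/\rho$ chunks $\Enc_1(u),\ldots,\Enc_T(u)\in\Sigma^\rho$. Distinct inputs then differ in at least $\gamma cp/\rho\geq\gamma T/2$ chunks. For $\tau\in[k]$, define $h_\tau:\Sigma^p\to\Sigma^T$ by
\begin{equation}\label{eq:hash}
h_\tau(u)=\big(G_\tau(\Enc_1(u)),\ldots,G_\tau(\Enc_T(u))\big).
\end{equation}
It is essential that the number $k$ of hash functions depends on neither $p$ nor $g$.

\subsection{A splitting-based reduction}
Consider a system of width $w>w_0$, and set $p=\lceil w/b\rceil$, so that $64\leq p\leq2w/b$. Its \emph{splitting} is the system constructed in the following three steps.

\subsubsection{Blocks}
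For each set that occurs as some $V_i$ or as an interface, fix one ordered partition into $b$ possibly empty blocks of at most $p$ variables. All agents use the same partition of a given set. A block is identified by the set and its position in the partition. Its assignments are regarded as elements of $\Sigma^p$ by ordering the variables and padding with zeros.

Each agent $i$ thus has a list of $B$ blocks $P_1,\ldots,P_B$, whose dependence on $i$ we suppress. The first $b$ of them partition $V_i$. For $e\in[3]$, those with index in $K_e=\{eb+1,\ldots,(e+1)b\}$ partition $J_i^e$.

\subsubsection{New variables}
For every block $P$, introduce a set $W(P)$ of new variables, one for each gate of the encoding circuit. For every $\tau\in[k]$, introduce also a set $O(P,\tau)$ of $T$ new variables. The \emph{equations of $(P,\tau)$} state, gate by gate and chunk by chunk, that $W(P)$ holds the gate values on input $P$ and that $O(P,\tau)$ holds the value of $h_\tau$. Each equation involves at most $\rho+1=r$ variables.

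\subsubsection{New agents}
Replace agent $i$ by the agents $(i,I,\sigma,e)$, where $I\subseteq[B]$ with $|I|=r$, $\sigma\in[k]^B$ and $e\in[3]$. Writing $O_j=O(P_j,\sigma_j)$, the variable set of such an agent is
\begin{equation}\label{eq:vars}
\bigcup_{j\in I}\big(P_j\cup W(P_j)\big)\ \cup\bigcup_{j\in[B]}O_j.
\end{equation}
In other words, it sees $r$ blocks in full and one hash value of every block. Its constraints are the equations of $(P_j,\sigma_j)$ for $j\in I$, and all constraints of agent $i$ whose variables lie in $\bigcup_{j\in I}P_j$. Its three interfaces are
\begin{equation}\label{eq:inter}
\bigcup_{j\in I}P_j\cup\bigcup_{j\notin I}O_j,\qquad
\bigcup_{j\in[B]}O_j,\qquad
\bigcup_{j\in K_e}O_j.
\end{equation}

Algorithm~\ref{alg} repeats this operation until the tables are small enough to be written down. The intermediate systems are stored only through their variables, constraints and interfaces.

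\begin{algorithm}[t]
\caption{Basic reduction, with input $\varphi$ and $g$}\label{alg}
\begin{algorithmic}[1]
\STATE Draw $G_1,\ldots,G_k$ independently and uniformly.
\STATE Form one agent, with empty interfaces, whose variables and constraints are the variables and clauses of $\varphi$. The first bit of a symbol of $\Sigma$ is its truth value.
\WHILE{the width exceeds $w_0$}
\STATE Replace the system by its splitting.
\ENDWHILE
\STATE Return the matrix $H_0$ of the system.
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:basic}
There are absolute integer constants $\kappa\geq k$ and $\alpha\geq1$ such that, for $g\geq n^\kappa$, Algorithm~\ref{alg} runs in time polynomial in $g$ and $H_0$ has at most $g^\alpha$ columns. Moreover:
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $H_0v=0$ over the integers for some nonzero $0/1$ vector $v$ of weight at most $n^\kappa$.
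\item If $\varphi$ is unsatisfiable and Assumption~\ref{ass} holds, then $\spark_\F(H_0)>g$ for every field $\F$.
\end{enumerate}
\end{proposition}

\subsection{Statement of the main hardness result}
Proposition~\ref{prop:basic} already gives a polynomial gap. Combining it with the construction of Section~\ref{sec:amp} leads to our main result, which is proved in Section~\ref{sec:param}.

\begin{thm}\label{thm}
Fix $\varepsilon\in(0,1/2)$. There is a randomized polynomial-time algorithm that maps a 3-CNF formula $\varphi$ to a matrix $H$ with entries in $\{-1,0,1\}$ and $N$ columns, such that:
\begin{enumerate}
\item If $\varphi$ is satisfiable, there always exists a nonzero $z\in\N^N$ with $Hz=0$ and $\|z\|_1\leq N^\varepsilon$.
\item If $\varphi$ is unsatisfiable then, with probability at least $2/3$, $\spark_\F(H)>N^{1-\varepsilon}$ for every field $\F$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
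Fix $\delta\in(0,1)$ and a field $\F$, in particular $\F=\mathbb{R}$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time algorithm approximates $\spark_\F$ within a factor $N^{1-\delta}$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm} with $\varepsilon=\delta/2$. In the satisfiable case, divide $z$ by the greatest common divisor of its entries. The result is nonzero over every field, so $\spark_\F(H)\leq N^\varepsilon$. An approximation within $N^{1-2\varepsilon}$ therefore separates the two cases.
\end{proof}

\begin{remark}[Codes and lattices]
For the lattice $\{z\in\mathbb{Z}^N:Hz=0\}$, Theorem~\ref{thm} gives a gap of $N^{1/2-3\varepsilon/2}$ in the length of the shortest Euclidean vector. In view of \cite{SVP}, we claim no priority for this consequence or for the finite-field case of Corollary~\ref{cor}.
\end{remark}

\section{Amplifying the gap}\label{sec:amp}
\subsection{Plain tensor powers}
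Let $Y$ be the set of columns of $H_0$. The $d$-th tensor power of $\ker H_0$ consists of the arrays on $Y^d$ whose restrictions to all axis-parallel lines lie in $\ker H_0$. Both the minimum weight and the length are raised to the power $d$, so the exponent of the gap stays the same. However, we only need to exclude vectors of weight up to about $g^d$, which is much smaller than $|Y|^d$. We therefore hash the index set to a size close to $g^d$.

\subsection{Hashed tensor powers}
Let $d\geq2$, let $\Gamma$ be a finite abelian group, and let $\xi_1,\ldots,\xi_q:Y\to\Gamma$ be maps. For every word $\sigma\in([q]\cup\{*\})^d$ whose set $I$ of starred positions has $|I|\leq2$, introduce a table of unknowns $z_\sigma\in\F^{\Gamma\times Y^I}$. Impose the following equations.
\begin{enumerate}
\item[(a)] If $\sigma'$ arises from $\sigma$ by replacing the star in position $i$ by $\tau\in[q]$, then $z_{\sigma'}$ is the image of $z_\sigma$ under
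\[
(a,y_I)\mapsto\big(a+\xi_\tau(y_i),\,y_{I\setminus\{i\}}\big).
\]
\item[(b)] If $\sigma$ has exactly one star, then $H_0\,z_\sigma(a,\cdot)=0$ for every $a\in\Gamma$.
\end{enumerate}
The matrix $H$ of these equations has entries in $\{-1,0,1\}$, and its number of columns satisfies
\begin{equation}\label{eq:N}
|\Gamma|\leq N\leq(q+1)^d\,|\Gamma|\,|Y|^2.
\end{equation}

\begin{proposition}\label{prop:amp}
Let $\theta\geq1$ be an integer and $\eta=1/(24d^2)$. Suppose that the maps $\pi_\tau(a,y)=a+\xi_\tau(y)$, $\tau\in[q]$, form a $(\theta^d,\eta)$-lossless family on $\Gamma\times Y$.
\begin{enumerate}
\item If $H_0v=0$ for a nonzero $v\in\N^Y$, then $Hz=0$ for a nonzero $z\in\N^N$ with $\|z\|_1\leq((q+1)\|v\|_1)^d$.
\item If $\spark_\F(H_0)\geq4d\theta$, then $\spark_\F(H)>\theta^d$.
\end{enumerate}
\end{proposition}

\section{Soundness analysis and proof of Theorem~\ref{thm}}\label{sec:analysis}
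\subsection{Preparatory results}
We begin with three facts on hashing, whose proofs are in the Appendix. The first is a weighted version of \eqref{eq:lossless}.

\begin{lemma}\label{lem:weight}
Let $\pi_1,\ldots,\pi_k$ be any $(L,\eta)$-lossless family on $X$, and let $\omega:X\to\N$ be nonzero at no more than $L$ points. In each nonempty fibre of $\pi_\tau$, select one point at which $\omega$ is largest. Let $\ell_\tau$ be the sum of $\omega$ over the points not selected. Then the average of $\ell_\tau$ over $\tau$ is at most $\eta\sum_x\omega(x)$.
\end{lemma}

\begin{lemma}\label{lem:random}
The maps drawn in step 1 of Algorithm~\ref{alg} satisfy Assumption~\ref{ass} with probability at least $2/3$.
\end{lemma}

Collect the hash functions \eqref{eq:hash} into the linear map
\[
A:\F^{\Sigma^p}\to\F^{[k]\times\Sigma^T},\qquad
(Av)(\tau,\cdot)=(h_\tau)_\#v.
\]

\begin{lemma}\label{lem:hash}
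Under Assumption~\ref{ass}, $\|Av\|_0\geq\|v\|_0$ whenever $\|v\|_0\leq g$.
\end{lemma}

For an array with several indices, let $A^I$ denote the application of $A$ along each index in $I$. Lemma~\ref{lem:hash}, used on one axis-parallel line at a time, has the following consequence.
\begin{itemize}
\item[($\ast$)] On arrays in which each index $j\in I$ ranges over a fixed set $U_j\subseteq\Sigma^p$ with $|U_j|\leq g$, the map $A^I$ does not decrease weight. In particular, it is injective.
\end{itemize}

\subsection{Analysis of the basic reduction}
\subsubsection{One splitting}
The central step shows that a sparse solution of the split system comes from a solution of the original one that is no heavier.

\begin{lemma}\label{lem:split}
Under Assumption~\ref{ass}, the splitting of a $g$-sound system is $g$-sound.
\end{lemma}

\begin{proof}
Take a solution $(z_{i,I,\sigma,e})$ of the split system with weight at most $g$. For a block $P$, consider all agents $(i,I,\sigma,e)$ for which $P=P_j$ with $j\in I$, and let $U_P$ be the set of restrictions to $P$ of the support points of their tables. Then $|U_P|\leq g$.

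\emph{Step 1: a joint table for each old agent.}
Fix $i$ and write $U_j=U_{P_j}$. For $|I|=r$, define
\[
Z_I\big((u_j)_{j\in I},(\sigma_j,o_j)_{j\notin I}\big)
\]
as the sum of $z_{i,I,\sigma,e}$ over the assignments that give $P_j$ the value $u_j$ for $j\in I$, and $O(P_j,\sigma_j)$ the value $o_j$ for $j\notin I$. By the first interface in \eqref{eq:inter}, this depends on neither $e$ nor $(\sigma_j)_{j\in I}$. It vanishes unless $u_j\in U_j$ for all $j\in I$.

Similarly, let $Z((\sigma_j,o_j)_{j\in[B]})$ be the sum of $z_{i,I,\sigma,e}$ over the assignments that give every $O(P_j,\sigma_j)$ the value $o_j$. By the second interface, this depends on neither $I$ nor $e$. The equations of $(P_j,\sigma_j)$, $j\in I$, hold on the support of $z_{i,I,\sigma,e}$, and hence
\begin{equation}\label{eq:Z}
Z=A^IZ_I\quad\text{for every }I\text{ with }|I|=r.
\end{equation}

Every $j\in[B]$ belongs to some such $I$. Thus every line of $Z$ in direction $j$ lies in the subspace $A(\F^{U_j})$. An array with this property for all $j$ belongs to $\bigotimes_jA(\F^{U_j})$, as is seen by extending a basis of each subspace to a basis of its ambient space. Therefore $Z=A^{[B]}\nu$ for some $\nu\in\F^{U_1\times\cdots\times U_B}$. Comparing with \eqref{eq:Z} and using ($\ast$), we obtain
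\begin{equation}\label{eq:ZI}
Z_I=A^{[B]\setminus I}\nu.
\end{equation}
Property ($\ast$) also gives, for any fixed $I$,
\begin{equation}\label{eq:nu}
\|\nu\|_0\leq\|Z\|_0\leq\sum_{\sigma\in[k]^B}\|z_{i,I,\sigma,1}\|_0.
\end{equation}

\emph{Step 2: the old constraints.}
Let $u=(u_1,\ldots,u_B)$ be in the support of $\nu$. For any $I$ the slice $\nu(u_I,\cdot)$ is nonzero, so $Z_I(u_I,\cdot)\neq0$ by \eqref{eq:ZI} and ($\ast$). Hence some support point of a table $z_{i,I,\sigma,e}$ restricts to $u_j$ on $P_j$ for all $j\in I$.

Any two indices lie in a common $I$, so the $u_j$ agree wherever their blocks overlap. They are therefore the restrictions of a unique $x\in\Sigma^{V_i}$. Any constraint of agent $i$ has its variables in at most $r$ of the first $b$ blocks, and is imposed on the new agents whose set $I$ contains their indices. Hence $x\in X_i$. Setting $z_i(x)=\nu(u)$ defines a table $z_i$ supported on $X_i$, with $\|z_i\|_0=\|\nu\|_0$.

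\emph{Step 3: the old interfaces.}
Let $J=J_i^e$ have blocks $Q_1,\ldots,Q_b$. The marginal $M_i$ of $z_i$ on $J$ is obtained by summing $\nu$ over the indices outside $K_e$, and is an array on $U_{Q_1}\times\cdots\times U_{Q_b}$. Fix $\sigma$ and sum the identity $Z=A^{[B]}\nu$ over the values $o_j$ with $j\notin K_e$. This shows that the part of $A^{K_e}M_i$ indexed by $(\sigma_j)_{j\in K_e}$ is the marginal of $z_{i,I,\sigma,e}$ on its third interface.

That interface depends only on $J$ and on the $b$ hash indices used for its blocks. If $J$ is also an interface of $i'$, it follows that $M_i$ and $M_{i'}$ have the same image when $A$ is applied along all $b$ indices. By ($\ast$), $M_i=M_{i'}$.

\emph{Step 4: conclusion.}
The tables $z_i$ form a solution of the original system. Its weight is at most $g$ by \eqref{eq:nu}, so it is zero. For every $i$ we then have $\nu=0$, and $Z_I=0$ by \eqref{eq:ZI}. Thus each $z_{i,I,\sigma,e}$ has zero marginal on its first interface. An assignment that meets the constraints of this agent is determined by its restriction to that interface, since the remaining variables are gate and hash values of the blocks $P_j$, $j\in I$. Hence $z_{i,I,\sigma,e}=0$.
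\end{proof}

\subsubsection{Iterating the splitting}
It remains to control the size of the systems.

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
By \eqref{eq:const} and \eqref{eq:vars}, the splitting of a system of width $w$ has width at most
\[
rcp+BT\leq rcp+\frac{8bcp}{\rho}=\frac{bp}{4}\leq\frac w2.
\]
There are thus at most $\log_2n$ iterations. Each one multiplies the number of agents by $C=3\binom Brk^B$. With $\kappa=\max\{k,\lceil\log_2C\rceil\}$, the final system has $m\leq n^\kappa\leq g$ agents. The number of columns of $H_0$ is at most $m|\Sigma|^{w_0}\leq g^\alpha$, where $\alpha=3w_0+1$. An iteration adds $O(w)$ constraints to each agent, and each $G_\tau$ has $|\Sigma|^\rho$ entries, so the running time is polynomial in $g$.

A satisfying assignment of a system extends to its splitting by computing all gate and hash values. This proves 1). If $\varphi$ is unsatisfiable, the initial agent has no admissible assignment, so the initial system is $g$-sound. Repeated use of Lemma~\ref{lem:split} proves 2).
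\end{proof}

\subsection{Analysis of the hashed tensor power}
The tables with one star show that the support of a typical unstarred table splits into large classes in each of $d$ directions. The tables with two stars show that these directions are independent.

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
For 1), let $\sigma$ have star set $I$, and let $z_\sigma$ be the image of $v^{\otimes d}$ under
\[
(y_1,\ldots,y_d)\mapsto\Big(\sum_{j\notin I}\xi_{\sigma_j}(y_j),\,y_I\Big).
\]
Equations (a) hold by construction. If $|I|=1$, every $z_\sigma(a,\cdot)$ is a multiple of $v$, which gives (b). There are at most $(q+1)^d$ tables, and the entries of each are non-negative integers with sum $\|v\|_1^d$.

For 2), suppose that $z\neq0$ is a solution with $\|z\|_0\leq\theta^d$. Draw $\sigma$ uniformly from $[q]^d$, and let $S\subseteq\Gamma$ be the support of $z_\sigma$. Let $S_i\subseteq\Gamma\times Y$ be the support of the table obtained by starring position $i$. For $i\neq j$, let $S_{ij}$ be the support of the table obtained by starring $i$ and $j$, with points written as $(a,y_i,y_j)$. All these sets have at most $\theta^d$ points, and $S_{ij}$ does not depend on $\sigma_i$ or $\sigma_j$. Put $\mu=\E|S|$.

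\emph{Step 1: comparing the supports.}
By (a), $z_\sigma$ is the image of the table with stars at $i,j$ under
\[
\psi(a,y_i,y_j)=a+\xi_{\sigma_i}(y_i)+\xi_{\sigma_j}(y_j).
\]
Condition on the other letters of $\sigma$. Apply \eqref{eq:lossless} first to $\pi_{\sigma_j}$, separately for each value of $y_i$, and then to $\pi_{\sigma_i}$. After removing the conditioning, this gives $\E|\psi(S_{ij})|\geq(1-\eta)^2\,\E|S_{ij}|$. Hence $D_{ij}=|S_{ij}|-|\psi(S_{ij})|$ satisfies
\begin{equation}\label{eq:D}
\E D_{ij}\leq2\eta\,\E|S_{ij}|.
\end{equation}
At most $D_{ij}$ elements of $\Gamma$ have more than one preimage in $S_{ij}$. At least $|S_{ij}|-2D_{ij}$ have exactly one, and these belong to $S$. Therefore $\mu\geq(1-4\eta)\E|S_{ij}|$. Since also $|S_i|\leq|S_{ij}|$ by (a),
\begin{equation}\label{eq:mu}
\E|S_i|\leq\E|S_{ij}|\leq2\mu.
\end{equation}
If $\mu=0$, all tables with two stars would vanish, and by (a) so would $z$. Thus $\mu>0$.

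\emph{Step 2: good points.}
For each ordered pair $(i,j)$ with $i\neq j$, let
\[
\omega(a,y_j)=|\{y_i:(a,y_i,y_j)\in S_{ij}\}|.
\]
Select a maximizer of $\omega$ in the fibre of $\pi_{\sigma_j}$ over each $a'\in\Gamma$, and denote its second coordinate by $\lambda_{ij}(a')$. Call $x\in S$ \emph{good} if, for every ordered pair $(i,j)$, it has exactly one preimage $(a,y_i,y_j)$ in $S_{ij}$, and $(a,y_j)$ is a selected point.

Every $x\in S$ has at least one preimage in $S_{ij}$. By \eqref{eq:D}, Lemma~\ref{lem:weight} and \eqref{eq:mu}, the expected number of points of $S$ that fail the condition for a given pair is at most $3\eta\,\E|S_{ij}|\leq6\eta\mu$. The set $S^\circ$ of good points therefore satisfies
\begin{equation}\label{eq:good}
\E|S^\circ|\geq(1-6d^2\eta)\mu=3\mu/4.
\end{equation}

Let $x$ be good, with preimage $(a,y_i,y_j)\in S_{ij}$. By (a), the entries that lie over $x$ in the table with a star at $i$ receive a nonzero contribution from this preimage only. Hence $S_i$ has exactly one point that $\pi_{\sigma_i}$ maps to $x$. Denote it by $(a_i(x),y_i(x))$. It equals $(a+\xi_{\sigma_j}(y_j),y_i)$, and likewise $y_j(x)=y_j$. Since $(a,y_j)$ is selected,
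\begin{equation}\label{eq:label}
\begin{aligned}
x&=a_i(x)+\xi_{\sigma_i}(y_i(x)),\\
y_j(x)&=\lambda_{ij}(a_i(x))\quad\text{for all }j\neq i.
\end{aligned}
\end{equation}

\emph{Step 3: large classes.}
Partition $S^\circ$ into $i$-classes according to the value of $a_i(x)$, and let $m_i$ be the number of nonempty ones. By (b), every element of $\Gamma$ that occurs as a first coordinate in $S_i$ occurs there at least $4d\theta$ times. Hence $m_i\leq|S_i|/(4d\theta)$, and \eqref{eq:mu} gives $\theta\sum_i\E m_i\leq\mu/2$. In view of \eqref{eq:good}, we can fix $\sigma$ such that
\[
|S^\circ|>\theta\sum_{i=1}^dm_i.
\]
As long as some class has between $1$ and $\theta$ remaining points, delete those points. Each class causes at most one deletion, so a nonempty set $R\subseteq S^\circ$ survives. Every class that meets $R$ contains more than $\theta$ points of $R$.

\emph{Step 4: counting.}
Let $\Lambda=\{(y_1(x),\ldots,y_d(x)):x\in R\}$. By \eqref{eq:label}, distinct points of one $i$-class have different values of $y_i$ and equal values of every other $y_j$. Thus every axis-parallel line that meets $\Lambda$ contains more than $\theta$ points of $\Lambda$. In particular, more than $\theta$ slices of $\Lambda$ with fixed last coordinate are nonempty, and each has the same property in dimension $d-1$. By induction, $|\Lambda|>\theta^d$. This contradicts $|\Lambda|\leq|S|\leq\theta^d$.
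\end{proof}

\subsection{Choice of the parameters}\label{sec:param}
Proposition~\ref{prop:amp} requires a lossless family of additive form. We obtain it from multiplicity codes.

\begin{lemma}[Kalev and Ta-Shma \cite{KT}]\label{lem:KT}
Let $q$ be a prime, and let $s,D$ be integers with $15\leq s+1\leq D\leq q$. For every set $U$ of polynomials over $\F_q$ of degree less than $D$, the number of distinct tuples
\[
\big(\tau,f(\tau),f'(\tau),\ldots,f^{(s)}(\tau)\big),\qquad f\in U,\ \tau\in\F_q,
\]
is at least
\[
\Big(q-\frac{D(s+2)}{2}\,(q|U|)^{1/(s+2)}\Big)|U|.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm}]
Set $d=\lceil7\alpha/\varepsilon\rceil$, $s=d^2$ and $\eta=1/(24d^2)$. Let $q$ be the smallest prime such that
\begin{equation}\label{eq:q}
q\geq n^\kappa,\qquad(s+1)(s+2)\,q^{-1/(s+2)}\leq\eta.
\end{equation}
For fixed $\varepsilon$ we have $q=O(n^\kappa)$. The second condition implies $q\geq2s+2\geq4d$. Put $\theta=q^d$, and run Algorithm~\ref{alg} with $g=4d\theta\leq q^{d+1}$. As $d\geq\alpha+1$, the resulting matrix $H_0$ has
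\[
|Y|\leq q^{\alpha(d+1)}\leq q^{s+1}
\]
columns.

Let $\Gamma$ be the additive group of polynomials in $\F_q[t]$ of degree at most $s$. Identify $Y$ with a subset of $\Gamma$ and $[q]$ with $\F_q$, and define
\[
\xi_\tau(y)=t^{s+1}y\bmod(t-\tau)^{s+1}.
\]
The map $(a,y)\mapsto f=a+t^{s+1}y$ is injective, and $\pi_\tau(a,y)$ is the remainder of $f$ modulo $(t-\tau)^{s+1}$. This remainder determines $f(\tau),\ldots,f^{(s)}(\tau)$. Lemma~\ref{lem:KT} with $D=2s+2$ and \eqref{eq:q} therefore show that $(\pi_\tau)$ is $(q^s,\eta)$-lossless. Since $q^s=\theta^d$, Proposition~\ref{prop:amp} applies.

Let $H$ be the matrix of the hashed tensor power. By \eqref{eq:N},
\[
q^{d^2}\leq N\leq q^{2d}\,q^{d^2+1}\,q^{2\alpha(d+1)}\leq q^{d^2+7\alpha d},
\]
and $H$ can be computed in time polynomial in $n$.

If $\varphi$ is satisfiable, the first parts of Propositions~\ref{prop:basic} and~\ref{prop:amp} give a nonzero $z\in\N^N$ with $Hz=0$ and
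\[
\|z\|_1\leq((q+1)q)^d\leq q^{3d}\leq N^{3/d}\leq N^\varepsilon.
\]
If $\varphi$ is unsatisfiable, Assumption~\ref{ass} holds with probability at least $2/3$ by Lemma~\ref{lem:random}. In that event the second parts of the two propositions give, for every field $\F$,
\[
\spark_\F(H)>q^{d^2}\geq N^{d/(d+7\alpha)}\geq N^{1-\varepsilon}.\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:concl}
We showed that the sparsest vector in a real subspace cannot be approximated in polynomial time within $N^{1-\varepsilon}$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The proof combined a splitting operation that preserves the absence of sparse signed solutions with a hashed form of the tensor power.

Two questions remain. 1) Randomness is used only to draw $G_1,\ldots,G_k$. A deterministic polynomial-time construction of a family satisfying Assumption~\ref{ass} would give the same hardness under $\mathrm{P}\neq\mathrm{NP}$. 2) The exponent in the running time is extremely large, so the reduction says little about the trade-off between time and approximation factor.

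\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
For integers $t\geq1$, let $U_t=\{x:\omega(x)\geq t\}$, so that $|U_t|\leq L$. The sum of $\omega$ over $X$ is $\sum_t|U_t|$, and its sum over the selected points is $\sum_t|\pi_\tau(U_t)|$. Hence
\[
\ell_\tau=\sum_{t\geq1}\big(|U_t|-|\pi_\tau(U_t)|\big).
\]
Average over $\tau$ and apply \eqref{eq:lossless} to each $U_t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
Fix $U\subseteq\Sigma^\rho$ of cardinality $u\in[g]$, and reveal the $ku$ values $G_\tau(x)$, $x\in U$, $\tau\in[k]$, one at a time. Call a value a repeat if it has already occurred for the same $\tau$. Conditionally on the past, this has probability at most $u/|\Sigma|\leq|\Sigma|^{-1/2}$.

If \eqref{eq:lossless} fails for $U$, there are more than $\eta_0ku$ repeats. A union bound over their positions shows that this has probability at most
\[
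2^{ku}|\Sigma|^{-\eta_0ku/2}\leq2^{ku}|\Sigma|^{-(\rho+1)u}.
\]
There are at most $|\Sigma|^{\rho u}$ sets of cardinality $u$, and $|\Sigma|\geq2^{2k}\geq2^{k+2}$. The total failure probability is therefore at most $\sum_{u\geq1}4^{-u}=1/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Let $U$ be the support of $v$, and let $n_\tau$ be the number of points of $U$ that share their value under $h_\tau$ with another point of $U$. Pairing points within the fibres of $h_\tau$ produces at least $n_\tau/3$ disjoint pairs.

For $t\in[T]$, apply Lemma~\ref{lem:weight} to the family $(G_\tau)$ and to
\[
\omega_t(x)=|\{u\in U:\Enc_t(u)=x\}|,
\]
and denote the unselected sum by $\ell_{\tau,t}$. If the two members of a pair differ in chunk $t$, their chunks are distinct points in one fibre of $G_\tau$, and at least one of them is not selected. As the pairs are disjoint, at most $\ell_{\tau,t}$ of them differ in chunk $t$. Every pair differs in at least $\gamma T/2$ chunks, so
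\[
\frac{\gamma T}{2}\cdot\frac{n_\tau}{3}\leq\sum_{t=1}^T\ell_{\tau,t}.
\]
Averaging over $\tau$ gives
\[
\frac1k\sum_{\tau=1}^kn_\tau\leq\frac{6\eta_0}{\gamma}|U|=\frac{|U|}{2}.
\]
A point of $U$ that is alone in its fibre of $h_\tau$ yields a nonzero entry of $(h_\tau)_\#v$, over any field. Hence $\|Av\|_0\geq k|U|/2\geq|U|$.
\end{proof}

\end{document}
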